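# The Zero-Error Sum Capacity of the Binary Adder Channel Is Less Than 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-user binary adder channel when decoding must be free of errors. The upper bound 3/2 on its sum rate dates from 1969 and equals the sum capacity with vanishing error. We show that this bound is not attainable: every uniquely decodable pair $A,B\subseteq\{0,1\}^n$ satisfies $|A||B|<2^{1.482n}$. The proof builds cribbing into a code whose encoders do not cooperate, and charges the cribbed bits to a common message described by one auxiliary random variable (RV). The same argument separates the zero-error and vanishing-error sum capacities of cooperating encoders at every total cooperation rate below 0.43. We then consider the corner where one rate tends to 1. There, a partial cribbing argument lowers the bound on the other rate from 0.4228 to 0.38. Finally, we show that the error exponent of the channel tends to zero as the sum rate approaches 3/2.

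## I. Introduction

The binary adder channel is the multiple access channel (MAC) with inputs $X_1,X_2\in\{0,1\}$ and integer output $Y=X_1+X_2$. Its zero-error codes go back to Lindström [1], who placed the best sum rate between $\frac12\log_2 6$ and $3/2$. The value $3/2$ is the sum capacity with vanishing average error [2], [3]. Mattas and Östergård [4] raised the lower bound to 1.3178. To our knowledge the upper bound has not been lowered, and it has remained open whether the zero-error requirement costs any sum rate.

In this paper we settle this question by proving that the zero-error sum capacity is below 1.482. We do not determine its exact value.

Earlier converses improve on the vanishing-error region near its corners. When $R_1\to1$, Urbanke and Li [5] proved $R_2\le0.4921$, Ordentlich and Shayevitz [6] proved $R_2\le0.4798$, and Austrin, Kaski, Koivisto and Nederlof [7] proved $R_2\le0.4228$. The rate $R_2=1/4$ is achievable [8].

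Our starting point is a principle of Kopetz, Permuter and Shamai [9], which builds on [10]–[12]. Whatever the encoders learn about each other, through a link or by cribbing a deterministic function of the other's codeword, acts as one common message. A single auxiliary RV $U$, given which the inputs are independent, accounts for all of it.

We apply this principle to encoders that share nothing. Keep only the codeword pairs whose sum is 1 in a chosen coordinate. Within this subcode, each encoder knows the other's bit in that coordinate, as if it had cribbed it. Near sum rate $3/2$ this has three effects:

- the logarithm of the number of pairs drops by about 1;
- the output loses a coordinate, which was worth $3/2$ bits;
- the encoders gain one common bit, which is worth at most about $\frac12\ln2\approx0.35$ bits in the other coordinates.

Since $1+0.35<3/2$, repeating the operation should leave more pairs than outputs. Section II makes this precise.

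The closest earlier work is [6]. It introduced the reduction to a common message by forcing the sum to be 1 on a set of coordinates. It also bounds the resulting system through versions of our functions $L$ and $J$. The coordinates there come from a Sauer-type lemma, which is effective when one rate is close to 1. Our new step is to choose the coordinates one at a time. The one-auxiliary converse itself then guarantees that many pairs survive each choice, and no assumption on the individual rates is needed.

Section II defines the model and proves the sum-rate bound, with and without cooperation. Section III treats the corner point, and Section IV treats codes with a small error probability. Section V concludes. The calculations are collected in the appendices.

## II. The Zero-Error Binary Adder Channel with Cooperation

### A. Definitions and Main Results

We write $\log$ for the base-2 logarithm and $h$ for the binary entropy function.

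**Definition 1.** A *system* of length $n$ is a finite nonempty family $\{(A_u,B_u)\}_{u\in\mathcal U}$ of pairs of nonempty subsets of $\{0,1\}^n$. It has $M=|\mathcal U|$ *classes* and
$$N=\sum_u|A_u||B_u|$$
*triples* $(u,a,b)$, with $a\in A_u$ and $b\in B_u$. The system is *zero-error* if distinct triples have distinct sums $a+b$. A zero-error system with one class is a *uniquely decodable pair*.

Suppose that the encoders confer before transmission over links of total rate $R_0=C_{12}+C_{21}$. The message pairs that produce a given transcript form a product set. A zero-error code with rates $(R_1,R_2)$ therefore gives a zero-error system with $M\le2^{nR_0}$ and $N=2^{n(R_1+R_2)}$.

Define
$$L(\rho)=h\Big(\frac{1-\rho}{2}\Big)+\frac{1+\rho}{2},\qquad -1\le\rho\le1,$$
$$J(\rho)=2h\Big(\frac{1-\sqrt\rho}{2}\Big)-\frac{1-\rho}{2},\qquad 0\le\rho\le1,$$
and set $J(\rho)=3/2$ for $\rho<0$. For $0\le\rho\le1/3$, define
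$$G(\rho)=2-J(\rho)-\log(1-\rho),\qquad \Sigma(\rho)=\int_0^\rho\frac{-J'(r)}{G(r)}\,dr,$$
$$K(\rho)=\Sigma(\rho)-\ln\big(1+L(\rho)-J(\rho)\big).$$

Appendix A verifies the following properties.

- **(P1)** $L$ is concave and increases on $[-1,1/3]$, with $L(0)=3/2$.
- **(P2)** $J$ is concave on $[-1,1]$ and strictly decreasing on $[0,1]$, with $J(0)=3/2$.
- **(P3)** $G$ is positive and increasing, and $K$ is strictly increasing, with $K(0)=0$.

Let
$$R^*=L(1/3)-J(1/3)=\frac{\log(2+\sqrt3)}{\sqrt3}-\frac23=0.43028\ldots$$

**Theorem 1 (Zero-Error Sum Rate with Cooperation).** Let $0\le R_0\le R^*$, and let $\rho^*\in(0,1/3]$ solve
$$\Sigma(1/3)-\Sigma(\rho^*)=\ln\frac{1+R^*}{1+R_0}.\tag{1}$$
Every zero-error system of length $n$ with $M\le2^{nR_0}$ satisfies
$$\frac1n\log N\le R_0+J(\rho^*).\tag{2}$$
If $R_0<R^*$, the right side of (2) is strictly smaller than the vanishing-error sum capacity with total cooperation rate $R_0$.

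Equation (1) is equivalent to
$$\Sigma(\rho^*)=K(1/3)+\ln(1+R_0).\tag{3}$$
The right side lies in $(0,\Sigma(1/3)]$, so $\rho^*$ exists and is unique. Appendix B evaluates the case $R_0=0$ and gives our main result.

**Corollary 1 (No Cooperation).** For every $n\ge1$, every uniquely decodable pair $A,B\subseteq\{0,1\}^n$ satisfies
$$|A||B|<2^{1.482n}.$$

### B. Proof of Theorem 1

#### 1) Bounds with one auxiliary RV

**Lemma 1.** Let $X_1,X_2$ be binary and independent given $U$, and let $\rho=1-2\Pr\{Y=1\}$. Then
$$H(Y)\le L(\rho),\qquad H(Y|U)\le J(\rho).$$

*Proof.* When $\Pr\{Y=1\}$ is fixed, $H(Y)$ is largest if 0 and 2 are equally likely. This is the first bound.

For the second, fix $U=u$, and put $\eta_j=E[2X_j-1\,|\,U=u]$ and $r=\eta_1\eta_2$. Then
$$\Pr\{Y=1|u\}=\frac{1-r}{2},\qquad \Pr\{Y=2|u\}-\Pr\{Y=0|u\}=\frac{\eta_1+\eta_2}{2}.$$
If $r<0$, then $H(Y|U=u)\le L(r)\le3/2=J(r)$.

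If $r\ge0$, then $|\eta_1+\eta_2|/2\ge\sqrt r$. For fixed $r$, the entropy decreases in $|\eta_1+\eta_2|$. It is therefore at most its value at $\eta_1=\eta_2=\sqrt r$, which is $J(r)$.

The average of $r$ over $U$ is $\rho$, so (P2) and Jensen's inequality complete the proof. ∎

Given a system of length $m$, let $(U,X_1^m,X_2^m)$ be uniform on its triples. Then $X_1^m$ and $X_2^m$ are independent given $U$. If the system is zero-error, then $H(Y^m)=\log N$.

**Lemma 2.** Suppose that a system of length $m$ with $M$ classes satisfies
$$H(Y^m)\ge\log M+mJ(\rho)\tag{4}$$
for some $\rho\in[0,1/3]$. Then

(i) some coordinate $i$ has $\Pr\{Y_i=1\}\ge(1-\rho)/2$;

(ii) $H(Y^m)\le mL(\rho)$.

*Proof.* Let $\bar\rho=\frac1m\sum_i(1-2\Pr\{Y_i=1\})$. We have
$$H(Y^m)\overset{(a)}{\le}H(U)+\sum_{i=1}^mH(Y_i|U)\overset{(b)}{\le}\log M+mJ(\bar\rho),$$
where (a) follows from the chain rule and subadditivity, and (b) follows from Lemma 1 and the concavity of $J$. Comparison with (4) gives $\bar\rho\le\rho$, which implies (i). By Lemma 1 and (P1),
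$$H(Y^m)\le mL(\bar\rho)\le mL(\rho).\qquad∎$$

We now define the operation that creates cribbing. To *reduce* a system at coordinate $i$, replace each class $u$ by two classes $(u,z)$, $z\in\{0,1\}$, with
$$A_{u,z}=\{a\in A_u:a_i=z\},\qquad B_{u,z}=\{b\in B_u:b_i=1-z\}.$$
Then delete coordinate $i$ and discard the classes that have no triples. The cribbed bit $z$ has joined the auxiliary RV.

The reduced system has at most $2M$ classes. Its triples correspond one-to-one to the old triples with $a_i+b_i=1$, so there are $N\Pr\{Y_i=1\}$ of them. The deleted output symbol is the same for all these triples. Hence reduction preserves the zero-error property.

#### 2) Converse

Fix $0<\rho_0<\rho\le1/3$, and put
$$\sigma=\Sigma(\rho)-\Sigma(\rho_0),\qquad k^*=\lfloor(n-1)(1-e^{-\sigma})\rfloor.$$
For $0\le k\le k^*$, define $\rho_k\in[\rho_0,\rho]$ by
$$\Sigma(\rho_k)=\Sigma(\rho_0)+\ln\frac{n-1}{n-k-1}.$$
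For $j<k^*$,
$$
\begin{aligned}
J(\rho_j)-J(\rho_{j+1})&=\int_{\rho_j}^{\rho_{j+1}}G(r)\Sigma'(r)\,dr\\
&\overset{(a)}{\ge}G(\rho_j)\ln\frac{n-j-1}{n-j-2}\\
&\overset{(b)}{\ge}\frac{G(\rho_j)}{n-j-1},
\end{aligned}
$$
where (a) holds because $G$ increases, and (b) follows from $\ln t\ge1-1/t$. Consequently,
$$\log\frac{1-\rho_j}{2}=1-J(\rho_j)-G(\rho_j)\ge1+(n-j-1)J(\rho_{j+1})-(n-j)J(\rho_j).$$
Summing over $j<k$ gives
$$\sum_{j<k}\log\frac{1-\rho_j}{2}\ge k+(n-k)J(\rho_k)-nJ(\rho_0).\tag{5}$$

Now suppose that a zero-error system $\mathcal S_0$ of length $n$ satisfies
$$\log M\le nR_0,\qquad \log N\ge nR_0+nJ(\rho_0).\tag{6}$$
Cartesian powers of a system preserve (6) and the zero-error property. We may therefore take $n$ arbitrarily large.

We construct zero-error systems $\mathcal S_k$ of length $n-k$, for $0\le k\le k^*$, with
$$M_k\le2^kM,\qquad N_k\ge N\prod_{j<k}\frac{1-\rho_j}{2}.\tag{7}$$
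This holds for $k=0$. If it holds for $k$, then (5) and (6) show that the output of $\mathcal S_k$ satisfies
$$H(Y^{n-k})=\log N_k\ge nR_0+k+(n-k)J(\rho_k).\tag{8}$$
Since $\log M_k\le nR_0+k$, Lemma 2 applies with parameter $\rho_k$. If $k<k^*$, reducing at the coordinate supplied by part (i) gives $\mathcal S_{k+1}$ and preserves (7).

At $k=k^*$ we use part (ii). Together with (8) and $\rho_{k^*}\le\rho$, it gives
$$nR_0+k^*+(n-k^*)J(\rho)\le(n-k^*)L(\rho).$$
Dividing by $n$ and letting $n\to\infty$, we obtain
$$1+R_0\le e^{-\sigma}\big(1+L(\rho)-J(\rho)\big).\tag{9}$$

If (2) failed, then (6) would hold for some $\rho_0\in(0,\rho^*)$, by the continuity of $J$. With $\rho=1/3$, inequality (9) would read
$$\Sigma(1/3)-\Sigma(\rho_0)\le\ln\frac{1+R^*}{1+R_0}.$$
This contradicts (1), because $\Sigma$ is strictly increasing. Thus (2) holds.

#### 3) Achievability with vanishing error

By Willems' theorem [11], which is the case without cribbing in [9, Theorem 1], the vanishing-error sum capacity is
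$$\max_{P(u)P(x_1|u)P(x_2|u)}\min\{H(Y),\,H(Y|U)+R_0\}.$$
For $R_0<R^*$, choose $\hat\rho\in[0,1/3)$ with $L(\hat\rho)-J(\hat\rho)=R_0$. Let $U$ be uniform on $\{-1,1\}$. Given $U$, let the inputs be independent with
$$\Pr\{X_j=1|U\}=\frac{1+U\sqrt{\hat\rho}}{2}.$$
Then $H(Y)=L(\hat\rho)$ and $H(Y|U)=J(\hat\rho)$, so the sum rate $R_0+J(\hat\rho)$ is achievable with vanishing error. By (3) and (P3),
$$\Sigma(\rho^*)>K(\hat\rho)+\ln(1+R_0)=\Sigma(\hat\rho).$$
Hence $\rho^*>\hat\rho$ and $J(\rho^*)<J(\hat\rho)$. This proves the last assertion of Theorem 1. ∎

## III. Partial Cribbing at the Corner Point

We now turn to pairs in which one code has rate close to 1. For $0\le\epsilon\le1$, let
$$\theta=\sqrt{\epsilon(\ln2)/2},\qquad \Delta(\epsilon)=h(\theta)+\theta.$$
Note that $\Delta(\epsilon)\to0$ as $\epsilon\to0$.

**Theorem 2 (Corner Point).** If $(A,B)$ is uniquely decodable and $|A|\ge2^{n(1-\epsilon)}$, then
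$$R_2=\frac1n\log|B|<0.38+\Delta(\epsilon).$$

As in [5] and [7], we use the fact that such a set $A$ is close to most of the cube. We need it in the form of Marton's transportation inequality [13]. If a law on $\{0,1\}^n$ has divergence at most $n\epsilon$ bits from the uniform law, then the two laws have a coupling with expected Hamming distance at most $n\theta$.

**Lemma 3.** Let $(A,B)$ be as in Theorem 2. For every joint law under which $X_1^n$ is uniform on $\{0,1\}^n$ and $X_2^n\in B$,
$$H(X_1^n,X_2^n|Y^n)\le n\Delta(\epsilon).$$

*Proof.* Couple $X_1^n$ to a vector $\tilde X^n$ that is uniform on $A$, at expected distance at most $n\theta$. Let $D^n=\tilde X^n-X_1^n\in\{-1,0,1\}^n$. The function $h(t)+t$ is concave and increases on $[0,2/3]$, and $\theta<2/3$. Hence $H(D^n)\le n\Delta(\epsilon)$.

The vector $Y^n+D^n=\tilde X^n+X_2^n$ determines $X_2^n$, by unique decodability. Thus $(Y^n,D^n)$ determines both inputs. ∎

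*Proof of Theorem 2.* Let $X_2^n$ be uniform on $B$. Let $Z^n$ be obtained from $X_2^n$ by erasing each symbol independently with probability $1/2$.

We let Encoder 1 crib $Z_i$ causally. Define recursively
$$\pi_i=\Pr\{X_{2,i}=1|X_1^{i-1}\}.$$
If $Z_i$ is not erased, set $X_{1,i}=1-Z_i$. Otherwise draw $X_{1,i}\sim\mathrm{Bernoulli}(\pi_i)$ with fresh randomness. Then
$$\Pr\{X_{1,i}=1|X_1^{i-1}\}=\tfrac12(1-\pi_i)+\tfrac12\pi_i=\tfrac12,$$
so $X_1^n$ is uniform on the cube. Put
$$x=\frac1n\sum_{i=1}^nE(1-2\pi_i)^2\in[0,1].$$
We derive two bounds on $R_2$, one decreasing and one increasing in $x$.

*First bound.* Adding an independent uniform vector to $X_2^n$ produces an erasure channel with erasure probability $1/2$. Lemma 3 therefore gives $H(X_2^n|Z^n)\le n\Delta(\epsilon)$. Hence
$$
\begin{aligned}
n\big(R_2-\Delta(\epsilon)\big)&\le I(X_2^n;Z^n)\\
&\overset{(a)}{=}\frac12\sum_{i=1}^nH(X_{2,i}|Z^{i-1})\\
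&\overset{(b)}{\le}\frac12\sum_{i=1}^nE\,h(\pi_i),
\end{aligned}
$$
where (a) follows from the chain rule, and (b) follows from the Markov chain $X_{2,i}-Z^{i-1}-X_1^{i-1}$. The series (13) of Appendix A and Jensen's inequality give
$$R_2-\Delta(\epsilon)\le\frac12-\frac{\log e}{4}\Big(x+\frac{x^2}{6}+\frac{x^3}{15}\Big).\tag{10}$$

*Second bound.* Condition on $(X_2^n,X_1^{i-1})$. The event $X_{1,i}=X_{2,i}$ has probability $\pi_i/2$ if $X_{2,i}=1$, and probability $(1-\pi_i)/2$ if $X_{2,i}=0$. Therefore
$$\frac1n\sum_i\Pr\{Y_i\ne1\}=\frac{1+x}{4},\qquad H(X_1^n|X_2^n)=\sum_iE\,\psi(\pi_i),$$
where
$$\psi(p)=p\,h\Big(\frac p2\Big)+(1-p)\,h\Big(\frac{1-p}{2}\Big).$$
Gibbs' inequality with the reference law $(\frac16,\frac23,\frac16)$ gives
$$H(Y_i)\le\log\tfrac32+2\Pr\{Y_i\ne1\}.$$
Applying Lemma 3 to the cribbing encoder, we find
$$nR_2+H(X_1^n|X_2^n)\le H(Y^n)+n\Delta(\epsilon)\le n\Big(\log\frac32+\frac{1+x}{2}+\Delta(\epsilon)\Big).$$
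Appendix C shows that
$$\psi(p)\ge h(1/4)+0.1557(1-2p)^2+0.0222(1-2p)^4.\tag{11}$$
Since $\log\frac32+\frac12-h(1/4)<0.2737$, Jensen's inequality yields
$$R_2-\Delta(\epsilon)\le0.2737+0.3443x-0.0222x^2.\tag{12}$$

If $x\ge0.315$, the right side of (10) is below $0.3797$. If $x\le0.315$, the right side of (12) is below $0.37996$. ∎

## IV. Codes with a Small Error Probability

The converse of Section II tolerates a small number of errors. Let $P_e(n,R)$ be the least average error probability of a length-$n$ code without cooperation that has at least $2^{nR}$ message pairs. Define the error exponent
$$\mathcal E(R)=\limsup_{n\to\infty}-\frac1n\log P_e(n,R).$$
It is infinite at every rate below the zero-error sum capacity.

**Theorem 3 (Error Exponent near the Sum Capacity).** As $\delta\downarrow0$,
$$\mathcal E(3/2-\delta)\le\Big(\frac{2}{1-\ln2}+o(1)\Big)\delta.$$

*Proof.* Suppose that $0<\rho_0<\rho\le1/3$ satisfy
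$$J(\rho_0)<R,\qquad \Sigma(\rho_0)<K(\rho).$$
Define $\sigma$, $k^*$ and $\rho_k$ as in Section II. Assume that, for infinitely many $n$, some code with $N\ge2^{nR}$ message pairs has error probability
$$P_e\le\frac1n\Big(\frac{1-\rho}{2}\Big)^{k^*}.$$
At most $3^n$ pairs are decoded correctly, so $N\le4^n$ for large $n$. Also, $\log N\ge nJ(\rho_0)+3$ for large $n$.

Regard the code as a system with one class, counting repeated codewords with multiplicity. Lemma 2 and the reduction are unaffected by this convention.

Whenever a reduced system $\mathcal S_k$ satisfies (7), the fraction of its message pairs that are decoded wrongly is at most $P_eN/N_k\le1/n$. The deleted output symbols all equal 1, so Fano's inequality gives
$$H(Y^{n-k})\ge\log N_k-3\ge k+(n-k)J(\rho_k).$$
This replaces (8), and the induction proceeds as before. We arrive at (9) with $R_0=0$, which says that $K(\rho)\le\Sigma(\rho_0)$. This is a contradiction. Since $k^*\le n\sigma$, we conclude that
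$$\mathcal E(R)\le\sigma\log\frac{2}{1-\rho}.$$

Now let $R=3/2-\delta$. The formulas of Appendix A give
$$-J'(0)=\log e-\tfrac12,\qquad \Sigma'(0)=2\log e-1,\qquad K'(0)=\log e-1.$$
We may therefore choose the parameters so that
$$\Sigma(\rho_0)=2\delta+o(\delta),\qquad \rho=\frac{2\delta}{\log e-1}+o(\delta).$$
Then $\sigma=2\delta/(1-\ln2)+o(\delta)$, which proves the theorem. ∎

## V. Conclusions and Future Work

Zero-error decoding strictly reduces the sum capacity of the binary adder channel, from $3/2$ to less than 1.482. A loss persists at every cooperation rate below $R^*$. The proof imposes cribbing on a given code and absorbs all the cribbed bits into one auxiliary RV. A second cribbing construction gives $R_2\le0.38$ at the corner $R_1\to1$.

The exact sum capacity, which lies between 1.3178 and 1.482, remains open. So does the exact corner rate, which lies between $1/4$ and $0.38$. Each class of a reduced system is itself uniquely decodable, while Lemma 2 uses only entropy bounds for it. Exploiting this may lower the constant. The adder channel with more than two users is a further direction.

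## Appendix A: Properties (P1)–(P3)

We use the expansion
$$h\Big(\frac{1-\xi}{2}\Big)=1-\log e\sum_{j\ge1}\frac{\xi^{2j}}{2j(2j-1)},\qquad|\xi|\le1.\tag{13}$$
Let
$$c=\frac{\ln2}{2},\qquad \alpha(\rho)=\sum_{j\ge0}\frac{\rho^j}{2j+1}=\frac{\operatorname{artanh}\sqrt\rho}{\sqrt\rho}.$$
From (13),
$$J(\rho)=\frac32+\frac\rho2-\log e\sum_{j\ge1}\frac{\rho^j}{j(2j-1)},$$
and hence
$$-J'(\rho)\ln2=\alpha-c,\qquad G(\rho)\ln2=c(1-\rho)+2\rho\alpha.\tag{14}$$
The function $\alpha$ increases, and $\alpha\ge1>c$. Thus $J$ is concave and strictly decreasing on $[0,1]$, and its constant extension to the left is still concave. Also, $G$ is positive and increasing.

Next,
$$L'(\rho)=\frac12\log\frac{2(1-\rho)}{1+\rho}$$
decreases and vanishes at $\rho=1/3$. This proves (P1). Direct substitution gives
$$1+L-J=G+(1+\rho)L'.$$
In particular $1+R^*=G(1/3)$, and (14) gives the stated value of $R^*$. The same identity yields
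$$K'=\frac{-J'}{G}-\frac{L'-J'}{1+L-J}=\frac{L'\,[-(1+\rho)J'-G]}{G\,(1+L-J)}.$$
By (14), the bracket equals $[(1-\rho)\alpha-\ln2]/\ln2$. On $[0,1/3]$,
$$(1-\rho)\alpha\ge(1-\rho)\Big(1+\frac\rho3\Big)\ge\frac{20}{27}>\ln2.$$
Hence $K'>0$ on $[0,1/3)$. ∎

## Appendix B: Proof of Corollary 1

By (14),
$$\frac1{\Sigma'(\rho)}=2\rho+\frac{c(1+\rho)}{\alpha-c}.$$
Using $c<0.3466$ and $\alpha\ge1+\rho/3+\rho^2/5$, we obtain
$$(0.534+0.2\rho)(\alpha-c)-c(1+\rho)\ge0.0023-0.038\rho+0.173\rho^2.$$
This quadratic has a negative discriminant, so it is positive. Therefore
$$\Sigma'(\rho)\ge\frac1{0.534+2.2\rho}.$$
With $R_0=0$, equation (1) now gives
$$\ln(1+R^*)\ge\frac1{2.2}\ln\frac{0.534+2.2/3}{0.534+2.2\rho^*}.$$
Since $(1+R^*)^{2.2}<1.4303^{2.2}<2.1976$, it follows that
$$0.534+2.2\rho^*>\frac{1.2673}{2.1976}>0.5766.$$
Thus $\rho^*>0.0193$. By concavity,
$$J(\rho^*)\le\frac32-\Big(\log e-\frac12\Big)\rho^*<1.5-0.942\cdot0.0193<1.482.\qquad∎$$

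## Appendix C: Proof of (11)

Put $p=(1+\xi)/2$. Then
$$p\,h(p/2)\ln2=-\frac{(1+\xi)^2}{8}\ln\frac{1+\xi}{4}-\frac{(1+\xi)(3-\xi)}{8}\ln\frac{3-\xi}{4}.$$
Expanding the logarithms and adding the same expression at $-\xi$ gives
$$\psi(p)\ln2=h(1/4)\ln2+\frac{\ln3-2/3}{4}\,\xi^2+\sum_{\substack{k\ge4\\k\text{ even}}}\frac{1-(2k-1)3^{1-k}}{2k(k-1)(k-2)}\,\xi^k,$$
for $|\xi|\le1$. Every coefficient in the sum is positive, and the coefficient of $\xi^4$ is $5/324$. Finally,
$$\frac{\ln3-2/3}{4\ln2}>0.1557,\qquad \frac{5}{324\ln2}>0.0222.\qquad∎$$
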